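\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}

\title{Gaussian comparison of entropy and the capacity region\\ of interference channels with low interference}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The entire capacity region of the two-user Gaussian interference channel is determined, at all signal-to-noise ratios, whenever the cross gains and the interference-to-noise ratios lie below an absolute constant. It equals the Han--Kobayashi region with Gaussian inputs and power control. The regime contains channels for which power control is strictly necessary, and for one-sided channels in it the result proves that Costa's ``noiseberg'' scheme (2011) is optimal along the whole boundary. The converse rests on a dimension-free upper bound for the entropy of a sum of two arbitrary independent vectors in Gaussian noise. The error in this bound is quadratic in the fluctuations of a truncated posterior covariance matrix, and its coefficient can be made arbitrarily small.
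\end{abstract}

\section{Introduction}\label{sec:intro}

Let $X,B,B_G,Z$ be independent random vectors in $\R^n$, where $Z$ is standard Gaussian and $B_G$ is Gaussian with the covariance of $B$. By how much can $h(X+B+Z)$ exceed $h(X+B_G+Z)$? For Gaussian $X$ it cannot exceed it at all, and one might hope that in general
\begin{equation}\label{eq:hope}
h(X+B+Z)\overset{?}{\le}h(X+B_G+Z).
\end{equation}
This question is the main obstacle to converses for the two-user Gaussian interference channel (GIC)
\begin{equation}\label{eq:gic}
Y_1=X_1+bX_2+Z_1,\qquad Y_2=aX_1+X_2+Z_2,\qquad \E\|X_i\|^2\le nP_i .
\end{equation}
The capacity region is known under strong interference \cite{HK,Sato81}. For $a,b<1$ it is known to within half a bit per real dimension \cite{ETW}, and the sum capacity is known when the interference is low \cite{SKC,MK,AV}. Polyanskiy and Wu \cite{PW} proved \eqref{eq:hope} up to an error of order $\sqrt{nD(P_{B+Z}\|P_{B_G+Z})}$ and deduced the corner point conjectured by Costa \cite{Costa85}; see also \cite{BPS}. Their outer bound leaves the corner with infinite slope. A finite slope was obtained in \cite{GN,GNN}.

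For the rest of the boundary the natural candidate is the Han--Kobayashi region with Gaussian inputs. Already for the one-sided channel ($b=0$), Costa \cite{Costa11} found that this region is enlarged by power control: user 2 stays silent during part of the block, and user 1 raises its power there. These \emph{noiseberg} schemes exhaust the Gaussian Han--Kobayashi region \cite{CGNN}, and multi-letter Gaussian inputs add nothing \cite{NN}. Their optimality among all codes would have followed from an extremal inequality conjectured in \cite{CNNW}. However, \eqref{eq:hope} is false, since the skewness of $B$ can cancel that of $X$ \cite{AZ}, and Liu \cite{Liu} used this effect to disprove the conjecture. He also showed that the optimal Gaussian schemes are locally stable, which left their global optimality open.\footnote{General optimality claims appear in the preprints \cite{VP,Kh}. The region in \cite{VP} has no power control, which is incompatible with \cite{Costa11}. We have not verified \cite{Kh}. Neither is used here.}

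The main result of this paper (Theorem~\ref{thm:main}) is that there is an absolute constant $\varepsilon_0>0$ such that Gaussian Han--Kobayashi coding with power control achieves the whole capacity region whenever
\begin{equation}\label{eq:low}
a^2(1+P_1)\le\varepsilon_0,\qquad b^2(1+P_2)\le\varepsilon_0 .
\end{equation}
Thus the low-interference theorem of \cite{SKC,MK,AV}, which gives the sum rate, has a counterpart for the entire region. The powers may be arbitrarily large or small. In particular, \eqref{eq:low} includes channels on which fixed-power superposition coding is strictly suboptimal (Section~\ref{sec:corner}). The constant $\varepsilon_0$ is effective but extremely small, and we do not settle the case of general $a,b<1$.

Power control is what makes the converse delicate. Users gain by occupying different subspaces. A code for user 1 may select its subspace as a function of the message, and the covariance matrix does not reveal this. A tight converse has to show that user 2 cannot exploit such a subspace, while allowing it to exploit a fixed one.

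Our substitute for \eqref{eq:hope} is developed in Section~\ref{sec:ent}. We interpolate between the noise $X+Z$ and Gaussian noise. Along the interpolation, the second derivative of the mutual information is at most a covariance between the posterior covariance matrices of $X$ and of $B$. This yields a quadratic error term with a large coefficient (Proposition~\ref{prop:comp}). We then give the receiver increasingly accurate observations of $X$, in a way that costs nothing for Gaussian inputs. The error terms become martingale increments, and averaging makes the coefficient as small as we like (Theorem~\ref{thm:ent}). Section~\ref{sec:gic} applies this to the GIC. The interpolation is in the spirit of \cite{GT,BM}, and the use of posterior covariances along a Gaussian filtration is borrowed from stochastic localization \cite{Eldan}.

\paragraph{Notations}
Logarithms are natural, and $x\wedge y=\min(x,y)$. For matrices, $\|\cdot\|$ and $\|\cdot\|_F$ are the operator and Frobenius norms, and $\preceq$ is the semidefinite order. A scalar in a matrix expression stands for that multiple of the identity. Functions of a symmetric matrix, such as $\Sigma\wedge\gamma$, act on its eigenvalues. All channel inputs are bounded random vectors, which suffices for finite codebooks.

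\section{Gaussian comparison of information quantities}\label{sec:ent}

For a random vector $\Xi$ and a matrix $S\succeq0$, the \emph{observation at SNR $S$} is $O_S=S\Xi+S^{1/2}Z$. Put
\[
\Phi_\Xi(S)=2I(\Xi;O_S),\qquad \Sigma_\Xi(S)=\Cov(\Xi\,|\,O_S).
\]
The second quantity is a random matrix. We omit the subscript when $\Xi$ is clear, in particular for the pair $\Xi=(X,B)$. The channel output $H\Xi+Z$ is equivalent to $O_{H^\top H}$. The sum of two observations with independent noises, at SNRs $S$ and $A$, is a sufficient statistic and is an observation at SNR $S+A$. We always couple $O_S$ and $O_{S+A}$ in this way. By the chain rule and the maximum entropy bound,
\begin{equation}\label{eq:chain}
\Phi(S+A)\le\Phi(S)+\E\log\det(I+A\Sigma(S)).
\end{equation}
We use the standard derivative formulas \cite{GSV,PP,RPD}: along a smooth path $S\succeq0$,
\begin{equation}\label{eq:der}
\dot\Phi=\tr(\dot S\,\E\Sigma),\qquad \ddot\Phi=\tr(\ddot S\,\E\Sigma)-\E\tr(\dot S\Sigma\dot S\Sigma).
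\end{equation}

The first proposition is a form of the single-crossing property of the MMSE \cite{GWSV,BPPS}.

\begin{proposition}\label{prop:mono}
Fix $\Lambda\succeq0$ and define
\[
\Delta(S)=(I+\Lambda S)\Sigma(S)(I+S\Lambda)-\Lambda-\Lambda S\Lambda,\qquad T(S)=S(I+\Lambda S)^{-1}.
\]
Then $\E[\Delta(S+A)\,|\,O_S]\preceq\Delta(S)$ for $A\succeq0$. The same bound holds if $\Sigma(S+A)$ is replaced by $(I+\Sigma(S)A)^{-1}\Sigma(S)$ in the definition of $\Delta(S+A)$. Moreover,
\begin{equation}\label{eq:dT}
d\big[\Phi(S)-\log\det(I+\Lambda S)\big]=\tr(\E\Delta(S)\,dT).
\end{equation}
\end{proposition}

\begin{proof}
Let $C(S)=(I+\Lambda S)^{-1}\Lambda$ and $C'=C(S+A)$. Given $O_S$, estimate $\Xi$ linearly from the new observation, with gain $C'$. The error covariance is
\[
(I-C'A)\Sigma(S)(I-AC')+C'AC'=C'+(I-C'A)(\Sigma(S)-C(S))(I-AC').
\]
It dominates the error covariance $(I+\Sigma(S)A)^{-1}\Sigma(S)$ of the best linear estimator, which in turn dominates $\E[\Sigma(S+A)|O_S]$. The first two claims follow because $I-C'A=(I+\Lambda(S+A))^{-1}(I+\Lambda S)$. The last follows from \eqref{eq:der} and $dS=(I+S\Lambda)\,dT\,(I+\Lambda S)$.
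\end{proof}

From now on $X$ and $B$ are independent vectors in $\R^n$, and $K=\Cov(B)$. The \emph{deficit}
\[
D_B(y)=\log\det(I+Ky)-\Phi_B(y)
\]
is nonnegative and nondecreasing in $y\succeq0$, by Proposition~\ref{prop:mono} with $\Lambda=K$. If $S$ has upper left block $s$, then given $B$ the observation $O_S$ of $(X,B)$ is equivalent to an observation of $X$ at SNR $s$. Hence $\Phi(S)-\Phi_X(s)=2I(B;O_S)$. The next result compares this quantity with that of a Gaussian channel.

\begin{proposition}\label{prop:comp}
Let $S=\left(\begin{smallmatrix}s&c\\c^\top&e\end{smallmatrix}\right)$ with $s\succ0$. Let $\Theta$ be a bounded symmetric matrix, determined by the observation of $X$ at SNR $s$, such that $\Theta\preceq\Sigma_X(s)$. Put
\[
m=\E\Theta,\qquad \bar m=(I+\Cov(X)s)^{-1}\Cov(X),\qquad y=e-c^\top mc .
\]
Assume $y\succ0$, $e-c^\top s^{-1}c\succeq y/2$ and $y^{1/2}Ky^{1/2}\preceq2$. Then
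\begin{equation}\label{eq:comp}
\Phi(S)-\Phi_X(s)\le\log\det(I+Ky)-D_B(3y/4)+0.03\tr\big[KyK\,c^\top(\bar m-m)c\big]+3600^2\,\upsilon^2,
\end{equation}
where $\upsilon^2=\E\|y^{-1/2}c^\top(\Theta-m)c\,y^{-1/2}\|_F^2$.
\end{proposition}

\begin{proof}
After a linear change of $B$ we may assume $y=I$ and $K\preceq2$. Since $m\preceq\E\Sigma_X(s)\preceq\bar m\preceq s^{-1}$, the matrix $N=c^\top(\bar m-m)c$ satisfies
\[
0\preceq N\preceq c^\top(s^{-1}-m)c\preceq1/2 .
\]
For $\tau\in[0.995,1]$ let $y_\tau=\tau(I+K-\tau K)^{-1}$ and $C_\tau=(I+Ky_\tau)^{-1}K$. Then
\[
y_1=I,\qquad y_\tau\succeq3/4,\qquad 1\preceq\dot y_\tau\preceq3,\qquad \ddot y_\tau=2\dot y_\tau C_\tau\dot y_\tau .
\]
For $x\in[0,1]$ define
\[
S(x,\tau)=\begin{pmatrix}s&xc\\xc^\top&y_\tau+x^2c^\top mc\end{pmatrix},\qquad
F(x,\tau)=\Phi(S(x,\tau))-\Phi_X(s)-\log\det(I+Ky_\tau).
\]
The Schur complement of $s$ in $S(x,\tau)$ is at least $1/4$, so $F$ is well defined and smooth. We have to bound $F(1,1)$. At $x=0$ the vectors $X$ and $B$ remain independent given the observation, so
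\begin{equation}\label{eq:F0}
F(0,\tau)=-D_B(y_\tau)\le-D_B(3/4),\qquad F_x(0,\tau)=0 .
\end{equation}
Write $O$ for the observation at SNR $S(x,\tau)$, and $\Sigma_{UV}=\Cov(U,V|O)$.

\emph{Derivatives in $\tau$.} The linear estimation bound gives
\[
\E\Sigma_{BB}\preceq(K^{-1}+y_\tau-x^2N)^{-1}\preceq C_\tau+2C_\tau NC_\tau .
\]
Here we used $N\preceq(K^{-1}+y_\tau)/2$; singular $K$ is covered by continuity. With \eqref{eq:der} and the formula for $\ddot y_\tau$, this yields
\begin{align}
F_\tau&=\tr\dot y_\tau(\E\Sigma_{BB}-C_\tau)\le6\tr(K^2N)=:\kappa,\label{eq:Ft}\\
-F_{\tau\tau}&=\E\tr\big[(\dot y_\tau(\Sigma_{BB}-C_\tau))^2\big]\ge\E\|\Sigma_{BB}-C_\tau\|_F^2 .\label{eq:Ftt}
\end{align}

\emph{Derivatives in $x$.} Let $U=X+xmcB$ and $V=cB$. The quadratic form of $\partial_xS$ at $(X,B)$ is $2\langle U,V\rangle$, so \eqref{eq:der} gives
\[
F_{xx}=2\E\tr\big(m\Sigma_{VV}-\Sigma_{UU}\Sigma_{VV}-\Sigma_{UV}^2\big).
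\]
Let $\hat U=\E[U|O,B]$. Then $\Sigma_{UU}=\E[\Sigma_X(s)|O]+\Sigma_{\hat U\hat U}$ and $\Sigma_{UV}=\Sigma_{\hat UV}$. If $A$ is the conditional covariance of $(\hat U,V)$ and $J=\left(\begin{smallmatrix}0&I\\I&0\end{smallmatrix}\right)$, then
\[
\tr\big(\Sigma_{\hat U\hat U}\Sigma_{VV}+\Sigma_{\hat UV}^2\big)=\tfrac12\|A^{1/2}JA^{1/2}\|_F^2\ge0 .
\]
Together with $\Sigma_X(s)\succeq\Theta$, this gives $F_{xx}\le-2\E\tr[c^\top(\Theta-m)c\,\Sigma_{BB}]$. As $\Theta-m$ has mean zero, we may subtract $C_\tau$ from $\Sigma_{BB}$. By Cauchy--Schwarz and \eqref{eq:Ftt},
\begin{equation}\label{eq:Fxx}
F_{xx}\le2\upsilon\sqrt{-F_{\tau\tau}} .
\end{equation}

\emph{Integration.} For $z\in[0,1]$ set
\[
H(x,z)=\kappa(1-z)/200-D_B(3/4)-F(x,1-z/200).
\]
By \eqref{eq:F0}--\eqref{eq:Fxx},
\[
H(0,\cdot)\ge0,\quad H_x(0,\cdot)=0,\quad H_z\le0,\quad H_{zz}\ge0,\quad H_{xx}\ge-400\upsilon\sqrt{H_{zz}} .
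\]
Let $H_1(x)=\int_0^13z^2H\,dz$ and $H_2(x)=\int_0^14z^3H\,dz$. Two integrations by parts give
\[
H_1-H_2=-\frac{H_z(x,1)}{20}+\int_0^1\Big(\frac{z^4}4-\frac{z^5}5\Big)H_{zz}\,dz\ge\frac1{20}\int_0^1z^4H_{zz}\,dz .
\]
Let $M=\max_x(H_1-H_2)$, attained at $x_*$. Both weights are at most $4z^2$, so Cauchy--Schwarz gives
\[
H_j''\ge-1600\upsilon\sqrt{20M}\ge-7200\upsilon\sqrt M,\qquad j=1,2 .
\]
Since $H_j(0)\ge0$ and $H_j'(0)=0$, both $H_2(x_*)$ and $H_1(1)-H_1(x_*)$ are at least $-3600\upsilon\sqrt M$. Therefore
\[
H(1,0)\ge H_1(1)\ge M-7200\upsilon\sqrt M\ge-3600^2\upsilon^2,
\]
which is \eqref{eq:comp}.
\end{proof}

It is essential that $\Theta$ may be any minorant of the posterior covariance. For a good code, $\Sigma_X(s)$ can have rare and very large eigenvalues near the decoding threshold, and these can simply be cut off.

We now remove the large constant. Choose coordinates in which $K=\diag(L_1,\dots,L_n)$. Given scalars $r\ge3$ and $0<\gamma\le1/(2r)$, let $m_i(s)=\E\Sigma_X(s)_{ii}$ for scalar $s$. Let $\xi_i\ge0$ be a random variable whose law is defined by
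\[
\E\varphi(\xi_i)=\E\,\varphi(\Sigma_X(r))_{ii}\quad\text{for all functions }\varphi .
\]
Define $k_i$, $\theta_i$ and $d_i$ by
\begin{equation}\label{eq:defs}
\frac{k_i}{1+rk_i}=\E(\xi_i\wedge\gamma),\qquad \theta_i=\frac{L_i}{1+k_i+L_i},\qquad d_i(s)=(1+k_is)^2m_i(s)-k_i-k_i^2s .
\end{equation}
One may think of $k_i$ as the power of the part of $X$ that is undecodable at SNR $r$, and of $d_i(s)$ as the additional power that is undecodable at SNR $s$. By Proposition~\ref{prop:mono}, $d_i$ is nonincreasing. Also $d_i(r)\ge0$, since $m_i(r)=\E\xi_i$.

\begin{theorem}\label{thm:ent}
For every $\varepsilon>0$ there is $r\ge3$ such that, for all $n$, all independent $X,B$ and all $0<\gamma\le1/(2r)$,
\begin{equation}\label{eq:ent}
\begin{split}
2h(X+B+Z)-2h(X+Z)\le{}&\sum_{i=1}^n\Big[\log\Big(1+\frac{L_i}{1+k_i}\Big)-\frac{\theta_i^2}{10}\int_1^3d_i(s)\,ds+\varepsilon\Var(\xi_i\wedge\gamma)\Big]\\
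&-D_B\Big(\frac{(I+K)^{-1}}{10}\Big).
\end{split}
\end{equation}
\end{theorem}

\begin{proof}
Take an integer $M\ge2\cdot10^{10}/\varepsilon$ and let $r=3+100M$. Note that $k_i\le2\gamma\le1/r$. We write $k$ and $\theta$ for the diagonal matrices with entries $k_i$ and $\theta_i$, and put $\omega=(1+k+K)^{-1}$. We apply Proposition~\ref{prop:mono} to $(X,B)$ with $\Lambda=\diag(k,K)$, and to $X$ with $\Lambda=k$. The latter gives a matrix $\Delta_X(s)$ with $\E\Delta_X(s)_{ii}=d_i(s)$.

\emph{Step 1: a path of channels.} For $1\le s\le r$ let
\[
\tau=\max\Big(\frac{5-s}4,\frac12\Big),\qquad g=\frac{\omega}{1-\theta\tau},\qquad
S(s)=\begin{pmatrix}s&(1+ks)g\\(1+ks)g&\tau g+k(1+ks)g^2\end{pmatrix}.
\]
All blocks are diagonal. The Schur complement is $g[\tau-(1+ks)g/s]$. It is nonnegative because $g\preceq(1+k)^{-1}$ and $\tau\ge\frac{1+k_is}{s(1+k_i)}$. For $s\le3$ the number $2/(1+s)$ lies between the two sides of the last inequality, and its right side decreases in $s$. Also $S(1)=\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)$ is the SNR of $X+B+Z$. A $2\times2$ computation gives
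\[
\det(I+\Lambda S)=\det(1+ks)\det(1+K\tau g),\qquad
T(S)=\begin{pmatrix}\frac s{1+ks}-\theta g&\omega\\ \omega&\tau\omega\end{pmatrix}.
\]
So along the path $T_{12}$ is constant, $T_{11}$ increases and $T_{22}$ does not increase. Conditioning on $B$ shows that $\E\Delta_{11}(S)\succeq\E\Delta_X(s)$, while $\E\Delta_{22}(S)\preceq\Delta_{22}(0)=0$. By \eqref{eq:dT}, the function
\[
\Psi(s)=\Phi(S(s))-\Phi_X(s)-\log\det(I+K\tau g)
\]
therefore satisfies $\Psi'\ge\sum_id_i\theta_i|g_i'|$. On $[1,3]$ both $d_i$ and $|g_i'|$ are nonincreasing, and
\[
\theta_i(g_i(1)-g_i(3))=\frac{\theta_i^2}{(1+k_i)(2-\theta_i)}\ge0.4\,\theta_i^2 .
\]
Chebyshev's integral inequality now gives
\begin{equation}\label{eq:slide}
\Psi(1)\le\Psi(s)-0.2\sum_i\theta_i^2\int_1^3d_i\qquad(3\le s\le r).
\end{equation}
Observe that $\Psi(1)$ is the left side of \eqref{eq:ent} minus $\sum_i\log(1+L_i/(1+k_i))$.

\emph{Step 2: a martingale.} Let
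\[
\Gamma=(1+rk)\Big(\Sigma_X(r)\wedge\gamma-\frac k{1+rk}\Big)(1+rk)\preceq\Delta_X(r).
\]
Then $\E\Gamma_{ii}=0$, $\|\Gamma\|\le4\gamma\le1/8$, and $\E\|\Gamma\|_F^2\le16\sum_i\Var(\xi_i\wedge\gamma)$. For $0\le j\le M$ let $O_j$ be the nested observations of $X$ at SNRs $s_j=3+100j$. The matrices $\Gamma_j=\E[\Gamma|O_j]$ form a martingale, and $\Gamma_j\preceq\Delta_X(s_j)$ by Proposition~\ref{prop:mono}.

Fix $j\ge1$ and $s=s_j$. Here $\tau=1/2$ and $\omega\preceq g\preceq2\omega\preceq2$. Apply Proposition~\ref{prop:comp} conditionally on $O_{j-1}$, which leaves the law of $B$ unchanged. Use the SNR matrix $S(s)-\diag(s_{j-1},0)$, whose upper left block is $100$, and
\[
\Theta=(1+ks)^{-1}(k+k^2s+\Gamma_j)(1+ks)^{-1}.
\]
Then $y=g/2-g\Gamma_{j-1}g$, so $g/4\preceq y\preceq3g/4$. The hypotheses hold because $Kg\preceq2$, and because $c^2=(1+ks)^2g^2\preceq8g$ gives $e-c^2/100\succeq0.42g$. We average \eqref{eq:comp} over $O_{j-1}$. By the chain rule its left side becomes $\Phi(S(s))-\Phi_X(s)$. The four terms on the right are bounded as follows.
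\begin{itemize}
\item By concavity and $\E(\Gamma_{j-1})_{ii}=0$, we have $\E\log\det(I+Ky)\le\log\det(I+Kg/2)$.
\item The argument of the deficit satisfies $3y/4\succeq3\omega/16\succeq(I+K)^{-1}/10$.
\item By Proposition~\ref{prop:mono}, $0\preceq c(\bar m-m)c\preceq g(\Delta_X(s_{j-1})-\Gamma_{j-1})g$. Since $L_ig_i\le2\theta_i$, the mean of the third term is at most
\[
0.03\sum_i\tfrac34g_i^3L_i^2d_i(s_{j-1})\le0.18\sum_i\theta_i^2d_i(3)\le0.09\sum_i\theta_i^2\int_1^3d_i .
\]
\item Since $\|y^{-1/2}g\|^2\le8$, we have $\E\upsilon^2\le64\,\E\|\Gamma_j-\Gamma_{j-1}\|_F^2$.
\end{itemize}
Insert these bounds in \eqref{eq:slide} and average over $j=1,\dots,M$. The martingale increments are orthogonal, so the last term contributes at most $3600^2\cdot64\cdot16\,M^{-1}\sum_i\Var(\xi_i\wedge\gamma)$. This proves \eqref{eq:ent}.
\end{proof}

\section{Applications to Gaussian interference channels}\label{sec:gic}

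Let $a,b\le1$ and $P_1,P_2>0$, and let $\cR$ be the capacity region of \eqref{eq:gic}. Consider the following scheme with Gaussian codebooks. User 1 superposes a private layer of power $P'$ and a common layer of power $P''$, and user 2 sends one layer of power $L$. Both receivers decode the common layer first and then their own remaining layer. This achieves
\begin{equation}\label{eq:scheme}
\begin{aligned}
R_1&=\frac12\log\Big(1+\frac{P'}{1+b^2L}\Big)+\frac12\log\Big(1+\frac{a^2P''}{1+a^2P'+L}\Big),\\
R_2&=\frac12\log\Big(1+\frac{L}{1+a^2P'}\Big).
\end{aligned}
\end{equation}
There is also a mirror scheme with the users interchanged. Let $\cR_G$ be the closure of the set of rate pairs dominated by a time-sharing of finitely many such schemes, where only the \emph{time-averaged} powers must be at most $P_1$ and $P_2$. This convex set is contained in the Gaussian Han--Kobayashi region with power control, and hence in $\cR$.

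\subsection{A tight outer bound for large weights}

For $a>0$ and a weight $\lambda\ge1$ write
\[
t=a^2,\qquad t_L=t(1+b^2L),\qquad u=\lambda-1 .
\]
Put $\kappa=tP'$ and $w=tP''$ in \eqref{eq:scheme}. For prices $\alpha,\beta>0$, the largest value of $2(R_1+\lambda R_2)-\alpha(\kappa+w)-\beta L$ is
\begin{equation}\label{eq:G}
G=\max_{\kappa,w,L\ge0}\Big\{\log\Big(1+\frac\kappa{t_L}\Big)+\log\frac{1+\kappa+L+w}{1+\kappa}+u\log\Big(1+\frac L{1+\kappa}\Big)-\alpha(\kappa+w)-\beta L\Big\}.
\end{equation}
For the rest of the paper fix $\delta=10^{-7}$, $\varepsilon=10^{-9}$, and the number $r$ given by Theorem~\ref{thm:ent}.

\begin{theorem}\label{thm:outer}
There are absolute constants $a_0>0$ and $\lambda_0\ge2$ with the following property. Let $0<a\le a_0$, $0\le b\le a_0$, $\lambda\ge\lambda_0$ and $\alpha,\beta>0$, with $\beta\ge3\lambda b^2/\delta$. Then for all $n$ and all independent $X_1,X_2$,
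\begin{equation}\label{eq:outer}
2I(X_1;Y_1)+2\lambda I(X_2;Y_2)-\alpha t\,\E\|X_1\|^2-\beta\,\E\|X_2\|^2\le nG .
\end{equation}
\end{theorem}

We need two lemmas. The first is the genie of \cite{SKC,MK,AV}, written in terms of SNR matrices.

\begin{lemma}\label{lem:genie}
Let $\ell\succeq0$ be diagonal with $b^2\ell\preceq1/5$. There is an SNR matrix $S$ for $(X_1,X_2)$, whose blocks are functions of $\ell$, such that $2I(X_1;Y_1)\le\Phi(S)-\Phi_{X_2}(2b^2)$ and
\[
S\succeq\diag(1/3,0),\qquad S_{22}=2b^2,\qquad S_{11}-\frac{S_{12}^2\,\ell}{1+2b^2\ell}=\frac1{1+b^2\ell}.
\]
\end{lemma}

\begin{proof}
Give receiver 1 the extra signal $qX_1+bX_2+Z'$, where $q=b^2\ell/(1+b^2\ell)$ and $Z'$ is independent standard noise. Then $S_{11}=1+q^2$, $S_{12}=b(1+q)$ and $S_{22}=2b^2$. The identity follows by substitution, and $S\succeq\diag((1-q)^2/2,0)$ with $q\preceq1/6$.
\end{proof}

The second lemma is a scalar inequality. Call $(m,\xi)$ a \emph{profile} if $m:[0,r]\to[0,\infty)$ satisfies $m(1)\le1$, $\xi\ge0$ is a bounded random variable with mean $m(r)$, and
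\[
s\mapsto(1+\kappa s)^2m(s)-\kappa-\kappa^2s\quad\text{is nonincreasing for every }\kappa\ge0 .
\]
Each $(m_i,\xi_i)$ from Section~\ref{sec:ent} is a profile, by Proposition~\ref{prop:mono}. Given $\gamma$ and $L$, define $k,\theta,d$ as in \eqref{eq:defs}. Put $\rho_L=1/t_L-r$ and $N(\xi)=\rho_0\xi/(1+\rho_0\xi)$, and let $\cT(L)=\cT_1(L)+\cT_2(L)$, where
\begin{align*}
\cT_1(L)={}&\E\log(1+\rho_L\xi)+b^4L^2\Var N(\xi),\\
\cT_2(L)={}&\int_1^rm+\log(1+m(0)+L)-\alpha m(0)-\beta L\\
&+u\Big[\log\Big(1+\frac L{1+k}\Big)-\frac{\theta^2}{10}\int_1^3d+\varepsilon\Var(\xi\wedge\gamma)\Big].
\end{align*}

\begin{lemma}\label{lem:scalar}
There are absolute constants $a_0>0$ and $\lambda_0$ such that the following holds. If $0<a\le a_0$, $0\le b\le a_0$, $\lambda\ge\lambda_0$, $\alpha>0$ and $0<\beta<u+(\alpha\wedge1)$, then there is $\gamma\in(0,1/(2r)]$ such that $\cT(L)\le G$ for every profile and every $L\ge0$ with $b^2(1+L)\le\delta$.
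\end{lemma}

The proof is elementary and is given in Appendix~\ref{app:scalar}.

\begin{proof}[Proof of Theorem~\ref{thm:outer}]
Take $a_0,\lambda_0$ from Lemma~\ref{lem:scalar}, adjusted so that $ra_0^2\le\delta/4$ and $\lambda_0\ge2$. Put $X=aX_1$ and $B=X_2$. We may assume that both are centered and that $K=\diag(L_i)$.

Suppose first that $\beta\ge u+(\alpha\wedge1)$. We have $2I(X_2;Y_2)\le\E\|B\|^2$ and $I(X_1;Y_1)\le I(X;X+aZ)$, and also
\[
I(X_1;Y_1)+I(X_2;Y_2)\le I(X,B;X+B+aZ).
\]
Use the first two bounds if $\alpha\ge1$, and the first and third if $\alpha<1$. In both cases the left side of \eqref{eq:outer} is at most $n\max_{\kappa\ge0}\{\log(1+\kappa/t)-\alpha\kappa\}\le nG$.

Otherwise take $\gamma$ from Lemma~\ref{lem:scalar}. Call $i$ \emph{small} if $b^2(1+L_i)\le\delta$, and \emph{large} otherwise. Apply Lemma~\ref{lem:genie} with $\ell_i=L_i$ for small $i$ and $\ell_i=0$ for large $i$. In the variables $(X,B)$ the resulting SNR matrix dominates $\diag(r,0)$. By \eqref{eq:chain} and a Schur complement,
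\begin{equation}\label{eq:rx1}
2I(X_1;Y_1)\le\Phi_X(r)+\E\log\det(I+\rho\Sigma)+D_B(2b^2),
\end{equation}
where $\Sigma=\Sigma_X(r)$ and $\rho=\diag(\rho_{\ell_i})$. For large $i$ we have increased the entry of $\rho$ to $\rho_0$. Dropping the large coordinates from $\Phi_B$ and using the monotonicity of $D_B$ gives
\begin{equation}\label{eq:def}
D_B(2b^2)\le D_B\big((I+K)^{-1}/10\big)+\sum_{i\text{ large}}2b^2L_i .
\end{equation}
Write $\rho=(1-\chi)\rho_0$, so that $\chi_i=b^2\ell_i/((1+b^2\ell_i)(1-rt))$. Then $I+\rho\Sigma=(I-\chi N(\Sigma))(I+\rho_0\Sigma)$. By the inequalities of Hadamard and Jensen,
\begin{equation}\label{eq:had}
\E\log\det(I+\rho\Sigma)\le\sum_i\big[\E\log(1+\rho_0\xi_i)+\log(1-\chi_i\E N(\xi_i))\big]\le\sum_i\cT_1^{(i)}(\ell_i).
\end{equation}
Here the superscript refers to the profile $(m_i,\xi_i)$. The last step holds because $x\mapsto\log(1-\chi_ix)$ has second derivative at least $-2b^4\ell_i^2$ on $[0,1]$.

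For receiver 2 we use, with weight $1$, the bound
\[
2I(X_2;Y_2)\le\sum_i\log(1+m_i(0)+L_i)-\Phi_X(1),
\]
and, with weight $u\ge1$, Theorem~\ref{thm:ent}. The deficit in \eqref{eq:ent} absorbs the one in \eqref{eq:def}, and $\Phi_X(r)-\Phi_X(1)=\sum_i\int_1^rm_i$. With \eqref{eq:rx1} and \eqref{eq:had}, the left side of \eqref{eq:outer} is therefore at most
\[
\sum_{i\text{ small}}\cT^{(i)}(L_i)+\sum_{i\text{ large}}\big[\cT_1^{(i)}(0)+\cT_2^{(i)}(L_i)+2b^2L_i\big].
\]
Each small term is at most $G$ by Lemma~\ref{lem:scalar}.

For large $i$ put $\bar L=\delta/(2b^2)$. Then $b^2(1+\bar L)\le\delta$ and $L_i-\bar L\ge L_i/3$. We have $\cT_1(0)-\cT_1(\bar L)\le\log(\rho_0/\rho_{\bar L})\le2b^2L_i$. Since $\theta$ increases with $L$ and $d\ge0$,
\[
\cT_2(L_i)-\cT_2(\bar L)\le(\lambda/\bar L-\beta)(L_i-\bar L)\le-4b^2L_i .
\]
So each large term is at most $\cT^{(i)}(\bar L)\le G$.
\end{proof}

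\begin{corollary}\label{cor:steep}
If $0<a\le a_0$, $0\le b\le a_0$ and $b^2(1+a^2P_1+P_2)\le\delta/7$, then
\[
\max_{\cR}\,(R_1+\lambda R_2)=\max_{\cR_G}\,(R_1+\lambda R_2)\qquad\text{for all }\lambda\ge\lambda_0 .
\]
\end{corollary}

\begin{proof}
Let $W(p,P)$ be the supremum of $2(R_1+\lambda R_2)$ over time-sharings of \eqref{eq:scheme} in which the averages of $\kappa+w$ and $L$ are at most $p$ and $P$. This function is finite and concave. Let $(\alpha,\beta)$ be a supergradient at $(tP_1,P_2)$. Both entries are positive because $W$ is unbounded in each variable, and
\[
G\le W(tP_1,P_2)-\alpha tP_1-\beta P_2 .
\]
Now add power $x$ to user 2 in every slot. The first term in \eqref{eq:G} falls by at most $b^2x$, and the second does not fall. By convexity, the average of the third rises by at least $u\log(1+x/(1+tP_1+P_2))$. Letting $x\to0$ gives
\[
\beta\ge\frac u{1+tP_1+P_2}-b^2\ge\frac{3\lambda b^2}\delta .
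\]
Theorem~\ref{thm:outer} and Fano's inequality now give $2(R_1+\lambda R_2)\le W(tP_1,P_2)$ on $\cR$.
\end{proof}

\subsection{The capacity region}

\begin{theorem}\label{thm:main}
There is an absolute constant $\varepsilon_0>0$ such that $\cR=\cR_G$ for all $a,b\ge0$ and $P_1,P_2>0$ with $a^2(1+P_1)\le\varepsilon_0$ and $b^2(1+P_2)\le\varepsilon_0$.
\end{theorem}

\begin{proof}
Take $\varepsilon_0=\min(a_0^2,\ \delta/14,\ 1/(6\lambda_0))$. Both regions are compact, convex and closed under decreasing the rates. By symmetry it suffices to show that they have the same maximum of $R_1+\lambda R_2$ for every $\lambda\ge1$. If $6\lambda a^2(1+P_1)>1$, then $a>0$ and $\lambda\ge\lambda_0$, so Corollary~\ref{cor:steep} applies.

For the remaining weights we show that treating interference as noise is optimal, following the argument of \cite{SKC,MK,AV}. Let $D_i(s)=n\log(1+P_is)-\Phi_{X_i}(s)$. By Proposition~\ref{prop:mono} with $\Lambda=P_i$, this is a nonnegative convex function of $s/(1+P_is)$ that vanishes at $0$. Hence
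\begin{equation}\label{eq:conv}
\lambda D_1(2a^2)\le6\lambda a^2(1+P_1)D_1(1/3)\le D_1(1/3),\qquad D_2(2b^2)\le D_2(1/3).
\end{equation}
Take $S$ from Lemma~\ref{lem:genie} with $\ell=P_2$, and let $\Lambda=\diag(P_1,P_2)$. Along the segment from $\diag(1/3,0)$ to $S$, the increment $dT$ is positive semidefinite and has scalar blocks. So $\tr(\E\Delta\,dT)\le\tr(\Delta(0)\,dT)\le0$ by the power constraints. By \eqref{eq:dT}, $\Phi(S)\le\log\det(I+\Lambda S)-D_1(1/3)$, and the lemma gives
\[
2I(X_1;Y_1)\le n\log\Big(1+\frac{P_1}{1+b^2P_2}\Big)-D_1(1/3)+D_2(2b^2).
\]
Add $\lambda$ times the mirror inequality and use \eqref{eq:conv}. What remains is the value of \eqref{eq:scheme} at $(P',P'',L)=(P_1,0,P_2)$.
\end{proof}

\begin{remark}
If $a>0$ and $a^2(1+P_1)\le\varepsilon_0$, the theorem also gives the capacity region for every $b\ge1/a$, which includes the degraded channel $ab=1$ of \cite{Sato78}. The region is the one for $b=0$. Indeed, that region is always an outer bound. At $b=1/a$ the output $aY_1$ is a less noisy copy of $Y_2$. So receiver 1 can decode the common layer, then $X_2$, and then its private layer, at the rates \eqref{eq:scheme} computed for $b=0$. These three rates thus lie in the multiple-access region of receiver 1, which grows with $b$.
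\end{remark}

\subsection{The corner point and the need for power control}\label{sec:corner}

Let $b=0$. The corner established in \cite{PW} is the point \eqref{eq:scheme} with $(P',P'',L)=(0,P_1,P_2)$. Costa and Nair \cite{CN} showed that it maximizes $R_1+\lambda R_2$ over the Gaussian Han--Kobayashi region with power control exactly when $\lambda\ge\lambda_*$, where
\begin{equation}\label{eq:slope}
\lambda_*=1+\max\left\{\frac{(1-a^2)(1+P_2)}{a^2P_2},\ \frac{\log\frac1{a^2}-\frac{1-a^2}{1+a^2P_1+P_2}}{\log(1+P_2)-\frac{P_2}{1+P_2}}\right\}.
\end{equation}
Since $\lambda_*>1/a^2$, Corollary~\ref{cor:steep} shows that \eqref{eq:slope} also gives the slope of the capacity region at this corner, for $0<a^2\le\varepsilon_0$ and all $P_1,P_2$.

If the powers in \eqref{eq:scheme} may never exceed $(P_1,P_2)$, differentiating in $P'$ shows that the threshold is given by the first entry of the maximum alone. As $P_2\to0$ this entry is of order $1/P_2$, while the second is of order $1/P_2^2$. So for every $a>0$ and $P_1$ allowed by \eqref{eq:low}, and all small enough $P_2$, the convex hull of the fixed-power superposition schemes is strictly smaller than $\cR$. Theorem~\ref{thm:main} covers these channels as well. Combined with \cite{CGNN}, it shows that noiseberg schemes achieve their whole capacity region.

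\appendix
\section{Proof of Lemma~\ref{lem:scalar}}\label{app:scalar}

The idea is to read each value of $\xi\wedge\gamma$ as the MMSE of a Gaussian private layer. If this layer's power fluctuates, then a Gaussian scheme in which user 2 adapts its power to it gains an amount of order $u\Var(\xi\wedge\gamma)$. That gain pays for the error term of Theorem~\ref{thm:ent}. We truncate at the level where user 2 would fall silent.

We choose a small constant $\kappa_0$ depending only on $r$ and $\delta$, assume $t,b^2\le\kappa_0$, and then take $u$ large depending only on $r,\delta,\kappa_0$. Write $\hat\kappa=\kappa/(1+r\kappa)$, so that
\[
1+\rho_L\hat\kappa=\frac{1+\kappa/t_L}{1+r\kappa}.
\]
Let $\psi(z)=z-1-\log z$. We use
\begin{equation}\label{eq:psi}
\psi(z)\ge\frac{(z-1)^2}{2\max(1,z)}\quad(z>0),\qquad\psi(z^2)\le4\psi(z)\quad(0<z\le1).
\end{equation}

\subsection*{Step 1: the Gaussian problem}

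Let $\Omega(v)=\max_{w\ge0}\{\log(v+w)-\alpha w\}$. It is concave, with $\Omega'(v)=\alpha\wedge(1/v)$. Maximizing over $w$ in \eqref{eq:G} gives $G=\max f$, where
\[
f(\kappa,L)=\log\Big(1+\frac\kappa{t_L}\Big)-\log(1+\kappa)+\Omega(1+\kappa+L)-\alpha\kappa+u\log\Big(1+\frac L{1+\kappa}\Big)-\beta L .
\]
With $v=1+\kappa+L$, put
\[
\pi(\kappa,L)=\frac{\partial_Lf}u=\frac1v+\frac{\Omega'(v)-\beta-j}u,\qquad j=\frac{b^2\kappa}{(1+b^2L)(t_L+\kappa)} .
\]
The function $j$ lies in $[0,b^2]$, is nondecreasing in $\kappa$, and has $-2b^4\le\partial_Lj\le0$. Hence $\partial_\kappa\pi\le-1/v^2$ and $|\partial_L\pi|\le2$. The hypothesis on $\beta$ says that $\pi(0,0)>0$, so there is a unique $\kappa_*>0$ with $\pi(\kappa_*,0)=0$. For $\kappa\le\kappa_*$ we have $L+\pi(\kappa,L)/2\ge0$. Evaluating $f$ at that power gives
\begin{equation}\label{eq:adapt}
G\ge f(\kappa,L)+\frac u4\,\pi(\kappa,L)^2\qquad(\kappa\le\kappa_*).
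\end{equation}

Set $\bar\kappa=\kappa_*\wedge\kappa_0$ and $\gamma=\bar\kappa/(1+r\bar\kappa)$. Define the random variable $\kappa'\in[0,\bar\kappa]$ by $\hat\kappa'=\xi\wedge\gamma$, so that $\E\hat\kappa'=\hat k$. Let $V=\Var(\xi\wedge\gamma)$. On $[0,\gamma]$ the map $\hat\kappa\mapsto\kappa$ has derivative in $[1,2]$ and second derivative in $[0,4r]$. Thus
\begin{equation}\label{eq:mom}
V\le\Var\kappa',\qquad\E(\kappa'-k)^2\le4V,\qquad0\le\E\kappa'-k\le2rV .
\end{equation}

\subsection*{Step 2: the available slack}

Let $\zeta=(1+\rho_L\hat\kappa')/(1+\rho_L\hat k)$, which has mean $1$. Put
\[
J=-\E\log\zeta=\E\psi(\zeta),\qquad \sigma=G-f(k,L)+J\ge J .
\]
We claim that
\begin{equation}\label{eq:slack}
uV\le400\sigma,\qquad G-\E f(\kappa',L)\le(1+\delta)\sigma .
\end{equation}
Let $A=\alpha+u\theta$. If $A(t_L+k)\le8$, then \eqref{eq:psi} gives
\[
\sigma\ge J\ge\frac{\rho_L^2V}{2(1+\rho_L\hat k)(1+\rho_L\gamma)}\ge\frac V{4(t_L+k)(t_L+\bar\kappa)}\ge\frac{AV}{32(t_L+\bar\kappa)} .
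\]
Otherwise $\partial_\kappa f\le2/(t_L+k)-A/2\le-A/4$ on $[k/2,k]$. Since $V\le\bar\kappa k$, we then get
\[
\sigma\ge f(k/2,L)-f(k,L)\ge Ak/8\ge AV/(8\bar\kappa).
\]
In both cases $rAV\le\delta\sigma/4$, because $\kappa_0$ is small.

The first two terms of $f$ equal $\log(1+\rho_L\hat\kappa)-\log(1-(r-1)\hat\kappa)$, and the second summand is convex in $\hat\kappa$. The function $\Omega$ is increasing, with a $1$-Lipschitz derivative on $[1,\infty)$. The remaining terms are convex in $\kappa$, with slope at least $-A$ at $k$. So \eqref{eq:mom} gives
\begin{equation}\label{eq:jen}
G-\E f(\kappa',L)\le\sigma+2rAV+2V\le(1+\delta/2)\sigma+2V .
\end{equation}
If $L\ge1$, then $\theta\ge1/3$ and $uV\le3AV\le\sigma$. If $L\le1$, then $\partial_\kappa\pi\le-1/9$ on $[0,\bar\kappa]$, so by \eqref{eq:adapt} the left side of \eqref{eq:jen} is at least $uV/324$. For large $u$ this proves the first part of \eqref{eq:slack}. The second part then follows from \eqref{eq:jen}.

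\subsection*{Step 3: reduction to a remainder}

Let $\nu=\Omega'(1+k+L)\le\alpha\wedge\frac1{1+k}$ and $x=\rho_0(\xi-\gamma)_+/(1+\rho_0\gamma)$. Then
\begin{gather*}
\log(1+m(0)+L)\le\Omega(1+k+L)+\nu d(0),\qquad \int_1^rm=\log\frac{1+rk}{1+k}+\int_1^r\frac{d(s)\,ds}{(1+ks)^2},\\
\E\log(1+\rho_L\xi)\le\log(1+\rho_L\hat k)-J+\E\log(1+x).
\end{gather*}
Also $|N(\hat\kappa')-N(\hat k)|\le1.1|\zeta-1|/\max(1,\zeta)$ and $0\le N(\xi)-N(\hat\kappa')\le x\wedge1$. By \eqref{eq:psi}, it follows that $\Var N(\xi)\le5J+2\E(x\wedge1)$. Altogether,
\[
\cT(L)\le f(k,L)-(1-\delta)J+\varepsilon uV+R,
\]
where
\[
R=\E\big[\log(1+x)+2b^4L^2(x\wedge1)\big]+\int_1^r\frac{d(s)\,ds}{(1+ks)^2}-(\alpha-\nu)d(0)-\frac{u\theta^2}{10}\int_1^3d .
\]
By \eqref{eq:slack} we have $\varepsilon uV\le4\delta\sigma$. So $\cT(L)\le G$ follows from
\begin{equation}\label{eq:goal}
R\le(1-5\delta)\sigma .
\end{equation}
Recall that $d$ is nonincreasing, with $d(r)=(1+rk)^2\E(\xi-\gamma)_+$.

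\subsection*{Step 4: the case $\kappa_*\ge\kappa_0$}

Here $\gamma$ is a fixed constant and $\E x\le d(r)/\gamma$. Thus $R\le(C-u\theta^2/10)\int_1^3d$ with $C=r+2/\gamma$. If $L\ge\kappa_0/4$, then $R\le0$ for large $u$.

If $L<\kappa_0/4$, then $R\le8C$, because $d(1)\le4m(1)\le4$. On the other hand,
\[
\pi(k/2,L)\ge\pi(\kappa_0,0)+\frac1{1+3\kappa_0/4}-\frac1{1+\kappa_0}\ge\frac{\kappa_0}8 .
\]
Since $\partial_\kappa f\le1/\kappa$, we also have $f(k/2,L)\ge f(k,L)-\log2$. By \eqref{eq:adapt}, $\sigma\ge u\kappa_0^2/256-\log2$. So \eqref{eq:goal} holds for large $u$.

\subsection*{Step 5: preparations for the case $\kappa_*<\kappa_0$}

Now $\bar\kappa=\kappa_*$. Let $\eta=100\delta=10^{-5}$ and
\[
z(\kappa)=\max(\alpha,1)(t+\kappa),\qquad z_*=z(\kappa_*)\wedge1,\qquad Q=f(\kappa_*,0)-f(\kappa_*,L).
\]
The formula for $\pi$ gives $-2\ell\le\pi(\kappa_*,\ell)\le-(\ell\wedge1)/3$ for $\ell\ge0$. Therefore
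\begin{equation}\label{eq:Q}
\tfrac u6(L^2\wedge L)\le Q\le uL^2 .
\end{equation}
If $z_*<1$, then $\log(1+\kappa/t)-\alpha\kappa$ is maximal at $\kappa_1=1/\alpha-t>\kappa_*$, with value $G_0=\psi(\alpha t)\le G$. This is the best scheme in which user 2 is silent. In that case
\begin{equation}\label{eq:G0}
(1-\delta)\psi(z(\kappa))\le G_0-f(\kappa,0)\le2\psi(z(\kappa))\qquad(\kappa\le\kappa_*).
\end{equation}
Indeed, for $\alpha\ge1$ the middle expression equals $\psi(z(\kappa))$. For $\alpha<1$ we have $-1\le\Omega(1+\kappa)+\log\alpha\le\kappa$. So both the middle expression and $\psi(z(\kappa))$ are within $2$ of $\log\frac1{t+\kappa}$, which is large because $\kappa_0$ is small.

\subsection*{Step 6: the case $\kappa_*<\kappa_0$ and $Q\ge\eta\psi(z_*)$}

Let $p=\mathbb P(\xi>\gamma)$. On this event $\kappa'=\kappa_*$, so \eqref{eq:slack} and \eqref{eq:G0} give
\begin{equation}\label{eq:have}
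(1+\delta)\sigma\ge p\big[(1-\delta)\psi(z_*)+Q\big].
\end{equation}
This also holds when $z_*=1$, since $f\le G$.

Next, either $\alpha\ge4r$ or $u\theta^2\ge40r$. To see this, suppose $\alpha<4r$. If $L\ge1$, then $u\theta^2\ge u/9$. If $L\le1$, then $u\theta^2\ge Q/9\ge\eta\psi(8r\kappa_0)/9$. Both lower bounds exceed $40r$ by our choice of constants.

In either alternative, the nonnegative and nonincreasing function $d-d(r)$ contributes at most $0$ to $R$. Put $\bar\alpha=\max(\alpha,4r)$. Since $\int_1^r(1+ks)^{-2}ds=\frac r{1+rk}-\frac1{1+k}$, the constant $d(r)$ contributes at most
\[
-\Big(\bar\alpha-\frac r{1+rk}\Big)d(r)=-z'\,\E x,\qquad z'=\frac{(\bar\alpha(1+rk)-r)(t+\kappa_*)}{1-rt}\cdot\frac{1+rk}{1+r\kappa_*} .
\]
Maximizing $\log(1+x)-z'x$ over $x\ge0$ on the event $\xi>\gamma$, we obtain
\begin{equation}\label{eq:R}
R\le p\,\psi(z'\wedge1)+2pb^4L^2 .
\end{equation}

From $\bar\alpha\ge4r$ and $\bar\alpha(t+\kappa_*)\ge z_*$ we get $z'\ge z_*/2$. The identity
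\[
z_*(1+rk)-r(t+\kappa_*)=z_*(1-rt)-r(t+\kappa_*)(1-z_*)-z_*r(\kappa_*-k)
\]
also gives $z'\ge z_*-\iota$, where $\iota=4r\kappa_0(1-z_*)+3r(\kappa_*-k)$. Integrating $-\psi'(z)=(1-z)/z$ yields
\[
\psi(z'\wedge1)-\psi(z_*)\le\min\big\{\log2,\ 2\iota(1-z_*+\iota)/z_*\big\}.
\]
If $\psi(z_*)\ge1/\delta$, the first entry is at most $\delta\psi(z_*)$. Otherwise $z_*\ge e^{-1-1/\delta}$. Then, for small $\kappa_0$, the second entry is at most
\[
\tfrac\delta2(1-z_*)^2+C'(\kappa_*-k)^2\le\delta\psi(z_*)+C'(\kappa_*-k)^2,
\]
where $C'$ depends only on $r$ and $\delta$.

By \eqref{eq:mom} and \eqref{eq:slack}, $p(\kappa_*-k)^2\le1600\sigma/u$. By \eqref{eq:Q}, $2b^4L^2\le12Q/u$. So for large $u$, \eqref{eq:R} becomes
\[
R\le p\big[(1+\delta)\psi(z_*)+\delta Q\big]+\delta\sigma\le\Big[\frac{(1+\delta)(1+2\delta)}{1-\delta+\eta}+\delta\Big]\sigma .
\]
The last step uses \eqref{eq:have} and $Q\ge\eta\psi(z_*)$. Since $\eta=100\delta$, this proves \eqref{eq:goal}.

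\subsection*{Step 7: the case $\kappa_*<\kappa_0$ and $Q<\eta\psi(z_*)$}

Here $z_*<1$. We bound $\cT(L)$ directly, expanding around $\kappa_1$ instead of $k$. Let
\[
\tilde d(s)=(1+\kappa_1s)^2m(s)-\kappa_1-\kappa_1^2s,\qquad\nu_1=\frac1{1+\kappa_1},\qquad\zeta_1=\frac{1+\rho_0\xi}{1+\rho_0\hat\kappa_1}.
\]
Since $\tilde d$ is nonincreasing and $\alpha\ge r/(1+r\kappa_1)$,
\[
\int_1^r\frac{\tilde d(s)\,ds}{(1+\kappa_1s)^2}-(\alpha-\nu_1)\tilde d(0)\le-\Big(\alpha-\frac r{1+r\kappa_1}\Big)\tilde d(r)=1-\E\zeta_1 .
\]
Bounding $\log(1+m(0)+L)$ by its tangent at $1+\kappa_1$, we obtain
\[
\E\log(1+\rho_0\xi)+\int_1^rm+\log(1+m(0)+L)-\alpha m(0)\le G_0-\E\psi(\zeta_1)+\nu_1L .
\]
For the other terms of $\cT(L)$ we use $\Var N(\xi)\le1$ and
\begin{gather*}
\log\frac{1+\rho_L\xi}{1+\rho_0\xi}\le-\frac{b^2L\,\kappa'}{t+\kappa'}+b^4L^2,\qquad
\beta\ge\frac u{1+\kappa_*}+\nu_1-\frac{b^2\kappa_*}{t+\kappa_*},\\
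u\log\Big(1+\frac L{1+k}\Big)\le\frac{uL}{1+k}-2b^4L^2 .
\end{gather*}
The first follows from $\xi\ge\hat\kappa'$. The second follows from $\pi(\kappa_*,0)=0$ and $\Omega'(1+\kappa_*)\ge\nu_1$. The third follows from \eqref{eq:psi} for large $u$, as $b^2L\le L\wedge1$.

Put $y=\kappa_*-\kappa'\ge0$. Then $\kappa_*-k\le2\E y$ and $V\le\E y^2$. With $M=G-G_0+\psi(\zeta_1)\ge0$, we arrive at
\begin{equation}\label{eq:last}
\cT(L)-G\le\E\Big[-M+2uLy+\varepsilon uy^2+\frac{b^2Ly}{t+\kappa_*}\Big].
\end{equation}
We show that the bracket is never positive. This is clear if $y=0$. If $y>0$, then $\xi=\hat\kappa'$. Put $z=z(\kappa')<z_*$. Since $r(t+\kappa')\le\sqrt z/2$ for small $\kappa_0$,
\[
\zeta_1=\frac{(\alpha(1-rt)+r)(t+\kappa')}{1+r\kappa'}\le z+r(t+\kappa')(1-z)\le\sqrt z .
\]
By \eqref{eq:psi}, $\psi(z_*)\le\psi(z)\le4\psi(\zeta_1)\le4M$. This has three consequences.
\begin{itemize}
\item By \eqref{eq:Q} and the case hypothesis, $u(L^2\wedge L)\le24\eta M$.
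\item Since $\pi(\kappa',0)\ge y/(1+\kappa_*)^2$, \eqref{eq:adapt} and \eqref{eq:G0} give $G\ge G_0-2\psi(z)+uy^2/6$. So $uy^2\le48M$.
\item We have $y/(t+\kappa_*)=1-z/z_*\le1-z\le\sqrt{8M}$.
\end{itemize}
Using also $y\le1$ and $b^2L\le L\wedge1$, the three positive terms in \eqref{eq:last} are at most $2\sqrt{1152\eta}\,M$, $48\varepsilon M$ and $\sqrt{192\eta}\,M$. Their sum is less than $M$, which completes the proof.\qed

\end{document}
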